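\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,tikz-cd,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exam}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bA}{\mathbb A}\newcommand{\bB}{\mathbb B}
\newcommand{\bH}{\mathbb H}\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\C}{\mathbf C}\newcommand{\Fq}{\mathbf F_q}
\newcommand{\cHom}{\mathcal Hom}
\newcommand{\ft}{{}^\tau}
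\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}

\title{Heisenberg shtukas and the modularity of higher theta series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the generating series of special cycles on moduli stacks of orthogonal shtukas is automorphic with values in the Chow group, for any number of legs, in every codimension and at every level. The proof also covers symplectic shtukas, and unitary shtukas of any signature for a possibly ramified double cover. It rests on a vanishing theorem for the Chow groups of shtukas for a Heisenberg group.
\end{abstract}

\maketitle
\tableofcontents

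\section*{Introduction}

Let $X$ be a smooth projective curve over a finite field of odd characteristic, with function field $F$. Feng, Yun and Zhang \cite{FYZ1,FYZ2} constructed special cycles on the moduli stack of unitary shtukas with $r$ legs on $X$, and assembled their virtual classes into \emph{higher theta series}. For $r=0$ these are Weil's theta functions. For $r=1$ they are analogues of Kudla's generating series on integral models of Shimura varieties \cite{Ku2}.

They conjectured that the series are automorphic for all $r$ \cite[Conj.~4.15]{FYZ2}. The conjecture concerns an \'etale double cover of $X$, modifications of length one, and no level structure. It was proved for generic legs in \cite{FYZ3} (in cohomology) and \cite{FK} (in Chow groups). It was then proved in full in \cite{FYZ4}, using a motivic derived Fourier transform \cite{Zho} and a trace formula for virtual classes.

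Kudla's modularity conjecture was first posed for orthogonal groups. Over $\mathbf Q$ it is a theorem \cite{Bo,Zha,BR}, which extends to integral models \cite{HM}. In this paper we prove its counterpart for shtukas. For every $m\ge1$, the special cycles of codimension $mr$ on the stack of rank $n$ orthogonal shtukas are the Fourier coefficients of a function
\[
\Theta:\mathrm{Mp}_{2m}(\bA)\to \CH^{mr}(\Sht^r_{\mathrm O(n)})
\]
on the adelic metaplectic group. We show that
\[
\Theta(\gamma g)=\Theta(g)\qquad\text{for all }\gamma\in \mathrm{Sp}_{2m}(F).
\]
Here $m$, $n$ and $r$ are arbitrary, any level structure is allowed, and the legs range over the whole complement of the level. The full statement (Theorem~\ref{thm:main}) includes symplectic shtukas, and unitary shtukas for a possibly ramified cover, with modifications of any fixed type. In the setting of \cite[Conj.~4.15]{FYZ2} it gives a second proof of the theorem of \cite{FYZ4}. As far as we know, the orthogonal and symplectic cases are new, as are the unitary cases with level, ramification or higher signature.

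Classical theta constants are values of the Jacobi theta function, and the latter is determined up to a scalar by its Heisenberg symmetry \cite{We,Mu}. We argue in the same way with cycles. The tensor product of an orthogonal shtuka and a symplectic bundle $\cU$ on $X$ is a symplectic shtuka, and so has a Heisenberg group $\cH$. The stack $E(\cH)$ of $\cH$-torsors with Frobenius structure is smooth over $\Sht^r_{\mathrm O(n)}$ of relative dimension $2mr$. A Lagrangian subbundle of $\cU$ defines a cycle $J$ of codimension $mr$ on $E(\cH)$, and the theta series is the pullback of $J$ along the zero section. We must show that changing the Lagrangian multiplies $J$ by a scalar, and identify that scalar. Compare the theorem of Edidin and Graham \cite{EG} that maximal isotropic subbundles of a quadratic bundle have the same Euler class up to sign.

The main step takes place over an algebraically closed field. We prove that every class on $E(\cH)$ with nontrivial central character comes from the Lagrangian. This is a form, for shtuka cohomology, of the statement that the Fourier transform of the constant sheaf is a $!$-direct image from the zero section. For derived vector bundles that statement is Khan's \emph{cosupport} property \cite{Kh}, and we use the same name.

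Cosupport has two consequences. First, no fibre of $E(\cH)$ carries such classes above the middle dimension. Hence a relation between the cycles $J$ holds everywhere once it holds over the generic point of the moduli stack. Second, over that point the middle Chow groups form a quotient of the Schr\"odinger representation, and this determines the scalar. The proof uses only classical intersection theory.

\subsection*{Outline}

Section~\ref{sec:main} contains the definitions and statements. Section~\ref{sec:first} treats the geometry of the stacks of torsors and recovers the theta series from $J$. Section~\ref{sec:mod} deduces modularity from the cosupport property, which is proved in Section~\ref{sec:cosupp}. Appendix~\ref{sec:spread} records a lemma on Chow groups of families.

\subsection*{Conventions and notation}

\subsubsection*{The curve}
The curve $X$ is geometrically connected over $\Fq$, with $q$ odd. We write $\widehat\cO\subset\bA$ for the integral and full ad\`eles, $\Omega$ for the canonical bundle, and $\widehat\Omega\subset\Omega_\bA$ for its integral and adelic sections. Let $\Res:\Omega_\bA\to\Fq$ be the sum of the residues. We identify $H^1(X,\Omega)$ with $\Fq$ so that the torsor of rational differentials lying in $z+\widehat\Omega$ has class $\Res z$. Fix a nontrivial character $\psi:\Fq\to\C^\times$, and write $\psi$ also for $\psi\circ\Res$. For a finite set $\Sigma$ of places, a subscript or superscript $\Sigma$ denotes the components in or outside $\Sigma$.

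\subsubsection*{Chow groups}
Chow groups of Deligne--Mumford stacks have complex coefficients \cite{Vi,Kr}. A section $s$ of a smooth separated Deligne--Mumford morphism is a regular local immersion, so it has a refined Gysin map $s^!$. These maps commute with each other, with flat pullback and with finite pushforward. For a stack that is only locally of finite type, $\CH$ means the inverse limit over its open substacks of finite type.

\subsubsection*{Shtukas}
For $S$ over $\Fq$, let $\ft$ denote pullback by $\mathrm{id}\times\mathrm{Frob}_S$ on $X_S=X\times S$. A \emph{shtuka} $\cM$ over $S$ is a diagram of vector bundles on $X_S$,
\[
\cM_0\xleftarrow{\beta_1}\cM_1^\flat\xrightarrow{\alpha_1}\cM_1\xleftarrow{\beta_2}\cdots\xrightarrow{\alpha_r}\cM_r\simeq\ft\cM_0,
\]
in which the $\alpha_i$ and $\beta_i$ are generically isomorphisms on every fibre. Their cokernels are then finite and flat over $S$, and the supports of the cokernels are the \emph{legs}. Set
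\[
d(\cM)=\sum_i\operatorname{length}(\coker\alpha_i).
\]
Identity maps are allowed, so we may assume $r\ge1$. A vector bundle on $X$ gives a constant shtuka. Morphisms, exact sequences and tensor products with constant shtukas are defined termwise. We call $\cM$ \emph{tight} if $\cM_i^\flat=\cM_{i-1}\cap\cM_i$ on every geometric fibre.

Let $D\subset X$ be a finite subscheme disjoint from the legs. By Lang's theorem, the fixed points of Frobenius on $\cM_0|_{D\times S}$ form a finite \'etale group scheme $(\cM|_D)^\tau$ over $S$, which spans $\cM_0|_{D\times S}$ \cite{Dr}.

\section{Definitions and results}\label{sec:main}

\subsection{Special cycles}

Let $\cM$ be a shtuka over $S$. An \emph{$\cM$-torsor} $T$ over an $S$-scheme $Y$ consists of torsors $T_i$ and $T_i^\flat$ under $\cM_i$ and $\cM_i^\flat$ on $X_Y$, equivariant maps $T_{i-1}\leftarrow T_i^\flat\to T_i$, and an equivariant isomorphism $T_r\simeq\ft T_0$. The $\cM$-torsors form a commutative group stack $E(\cM)$ over $S$.

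A \emph{horizontal section} of $T$ is a compatible system of sections of all its terms. The functor $Z(T)\to Y$ of horizontal sections is the pullback of the zero section $0:S\to E(\cM)$ along $T$. For the trivial torsor we write $Z(\cM)$.

\begin{prop}\label{prop:E}\leavevmode
\begin{enumerate}
\item[(i)] The morphism $E(\cM)\to S$ is Deligne--Mumford, separated, of finite type, and smooth of relative dimension $d(\cM)$.
\item[(ii)] For every torsor $T$, the morphism $Z(T)\to Y$ is finite and unramified.
\item[(iii)] Let $\cM\to\cM'$ be an isomorphism outside a divisor of $X$ disjoint from the legs of both. Then $E(\cM)\to E(\cM')$ is a torsor under the finite \'etale group scheme $(\cM'/\cM)^\tau$.
\end{enumerate}
\end{prop}

See Subsect.~\ref{ss:E}. For $S$ smooth and $T$ a torsor over $S$, we define the virtual class
\[
[Z(T)]:=0^![S]\in\CH_{\dim S-d(\cM)}(Z(T)).
\]
In the situation of (iii), let $T'$ be the $\cM'$-torsor induced by $T$. The zero section of $E(\cM)$ is open and closed in the preimage of the zero section of $E(\cM')$, and the map between the two stacks is \'etale. Hence
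\begin{equation}\label{eq:clopen}
Z(T)\subset Z(T')\text{ is open and closed, and }[Z(T)]=[Z(T')]|_{Z(T)}.
\end{equation}

\subsection{Hermitian shtukas}

We treat three cases together:
\begin{itemize}
\item[(O)] $F'=F$ and $\epsilon=1$;
\item[(Sp)] $F'=F$ and $\epsilon=-1$;
\item[(U)] $F'$ is a quadratic \'etale $F$-algebra and $\epsilon=1$.
\end{itemize}
Let $\nu:X'\to X$ be the normalization of $X$ in $F'$. Fix a finite set $\Sigma$ of places containing the branch points of $\nu$. Fix also a line bundle $\mathfrak d$ on $X$, and identify its generic fibre with that of $\Omega$.

\begin{defn}
A \emph{Hermitian shtuka} of rank $n$ is a tight shtuka $\cF$, with legs disjoint from $\Sigma$, whose terms are rank $n$ bundles on $X'_S$ and whose maps are $\cO_{X'}$-linear. It is equipped with $\epsilon$-Hermitian forms $\cF_i\times\cF_i\to\nu^*\mathfrak d$ which are perfect outside $\Sigma$ and compatible with all the maps.
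\end{defn}

From now on $S$ is a smooth connected Deligne--Mumford stack of finite type over $\Fq$, with geometric generic point $\bar\eta$. We fix a Hermitian shtuka $\cF$ over $S$ and assume that \emph{no leg of $\cF_{\bar\eta}$ lies over a closed point of $X$}. We can then form the Tate module
\[
\widehat\cF=\varprojlim_D(\cF_{\bar\eta}|_D)^\tau,\qquad \bV=\widehat\cF\otimes_{\widehat\cO}\bA .
\]
This is a nondegenerate $\epsilon$-Hermitian space of rank $n$ over $\bA\otimes_FF'$, with form valued in $\Omega_\bA\otimes_FF'$. The group $\pi_1(S,\bar\eta)$ acts continuously on $\bV_\Sigma$ by isometries.

\begin{exam}\label{ex:moduli}
The stack $\Sht^r_{\mathrm O(n)}$ classifies points $x_1,\dots,x_r$ of $X$ together with a Hermitian shtuka of type (O) for which $\coker\alpha_i$ and $\coker\beta_i$ are line bundles on the graph of $x_i$. Here $d(\cF)=r$.

More generally, in all three cases, one may prescribe any fixed relative position for $(\cF_{i-1},\cF_i)$ at the $i$th leg, put $\cF_i^\flat=\cF_{i-1}\cap\cF_i$, and add a level structure $K_\Sigma$ along $\Sigma$. For non-minuscule positions this means the open Schubert stratum. The resulting stacks are Deligne--Mumford and smooth over $(X\smallsetminus\Sigma)^r$; see \cite{AH} and \cite[\S2]{La}. So each connected open substack $S$ of finite type satisfies our assumption, and $\pi_1(S,\bar\eta)$ acts on $\bV_\Sigma$ through $K_\Sigma$. All constructions below are compatible with shrinking $S$.
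\end{exam}

\subsection{The Weil representation}

Let $U=U^+\oplus U^-$ be the split $(-\epsilon)$-Hermitian space over $F'$, where $U^\pm=F'^m$ are isotropic and in duality. Let $G$ be the identity component of its isometry group. In the three cases $G$ is $\mathrm{Sp}_{2m}$, $\mathrm{SO}(m,m)$ and $\mathrm U(m,m)$. Let $P\subset G$ be the stabilizer of $U^+$.

Put $\bW=\bV\otimes_{F'}U$ and $\bW^\pm=\bV\otimes_{F'}U^\pm$. The trace of the product of the two forms is an alternating form $\langle\,,\rangle:\bW\times\bW\to\Omega_\bA$. The Heisenberg group is $\bH=\bW\times\Omega_\bA$, with the law
\begin{equation}\label{eq:law}
(w,z)(w',z')=(w+w',\,z+z'+\tfrac12\langle w,w'\rangle).
\end{equation}
On its abelian subgroup $\bB=\bW^+\times\Omega_\bA$ set $\psi(w,z)=\psi(z)$. The Schr\"odinger representation $(\rho,\cS)$ is the space of smooth functions $\phi$ on $\bH$, compactly supported modulo $\bB$, with $\phi(bh)=\psi(b)\phi(h)$ for $b\in\bB$. The group $\bH$ acts by right translation. This representation is irreducible, and restriction to $\bW^-=\bV^m$ identifies it with the Schwartz space. We have $\cS=\cS_\Sigma\otimes\cS^\Sigma$.

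Let $\widetilde G(\bA)$ be the metaplectic double cover in case (O), and $G(\bA)$ otherwise. It contains $G(F)$ and acts smoothly on $\cS$ by the Weil representation $\omega$, the tensor product of the local ones \cite{We,Ku1}. In case (U) this depends on a Hecke character $\chi$ of $F'$ whose restriction to $\bA^\times$ is the $n$th power of the quadratic character of $F'/F$. The representation $\omega$ commutes with the linear action of the isometries of $\bV$, and satisfies:
\begin{itemize}
\item[(W1)] $\omega(g)\rho(h)\omega(g)^{-1}=\rho(gh)$ for $h\in\bH$;
\item[(W2)] in cases (Sp) and (U), $\omega(p)\phi=\phi\circ p^{-1}$ for $p\in P(F)$.
\end{itemize}
The space $\bV$ need not come from a space over $F'$.

A \emph{lattice} $\Lambda\subset\bW$ is a compact open $\widehat\cO$-submodule. Put $\Lambda^\perp=\{w:\langle w,\Lambda\rangle\subset\widehat\Omega\}$. We call $\Lambda$ \emph{integral} if $\Lambda\subset\Lambda^\perp$, and \emph{self-dual} if equality holds. For $\Lambda$ integral, $K_\Lambda=\Lambda\times\widehat\Omega$ is a subgroup of $\bH$. Let $\phi_\Lambda\in\cS$ be the function supported on $\bB K_\Lambda$ with $\phi_\Lambda(bk)=\psi(b)$. If $\Lambda$ is self-dual, then $\phi_\Lambda$ spans $\cS^{K_\Lambda}$. We use the same notation in $\bW_\Sigma$ and $\bW^\Sigma$.

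\subsection{Theta series}

Let $\mathfrak c=\Omega\otimes\mathfrak d^{-1}$, a fractional ideal of $F$. Let $L_0\subset U\otimes\bA^\Sigma$ be the sum of $\mathfrak c$ times the standard lattice of $U^+$ and the standard lattice of $U^-$. Consider a lattice $L=gL_0$ with $g\in G(\bA^\Sigma)$. Then $\widehat\cF^\Sigma\otimes L$ is self-dual, and we denote the corresponding function by $\phi_L\in\cS^\Sigma$.

Let $L^-$ be the projection of $L$ to $U^-\otimes\bA^\Sigma$. By the Iwasawa decomposition, there is an $\bA^\Sigma$-point $u$ of the unipotent radical of $P$ with $uL^-\subset L$.

Let $\phi\in\cS_\Sigma$ be invariant under $\pi_1(S,\bar\eta)$. Choose a bundle $\cE$ on $X'$ whose dual $\cE^*$ has generic fibre $U^-$, agrees with $L^-$ outside $\Sigma$, and is so large at $\Sigma$ that $\widehat\cF_\Sigma\otimes\cE^*$ contains the support of $\phi$. The \emph{special cycle} is
\[
\pi:Z_\cE:=Z(\cHom_{\cO_{X'}}(\cE,\cF))\to S .
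\]
It has virtual codimension $d:=m\,d(\cF)$.

A point $t$ of $Z_\cE$ is an $m$-tuple of rational horizontal sections of $\cF$. Its Gram matrix $a$ is Frobenius-invariant. So $a$ is defined over $F'$ and is locally constant, which gives a finite decomposition $Z_\cE=\coprod_aZ_\cE(a)$. The expansion $t_\Sigma\in\bV_\Sigma^m$ is defined up to monodromy, so $\phi(t_\Sigma)$ is a locally constant function on $Z_\cE$. Let $f_1,\dots,f_m$ be the basis of $U^-$. The element
\[
\langle ut,t\rangle=\sum_{j,k}\tr_{F'/F}\big(a_{jk}\langle uf_j,f_k\rangle\big)\in\Omega_{\bA^\Sigma}
\]
depends only on $a$. Put $\psi_L(a)=\psi(\frac12\langle ut,t\rangle)$, and define
\begin{equation}\label{eq:theta}
\theta_L(\phi):=\sum_a\psi_L(a)\,\pi_*\big(\phi(t_\Sigma)\,[Z_\cE(a)]\big)\in\CH^d(S).
\end{equation}
This is independent of $\cE$ by \eqref{eq:clopen}. It is independent of $u$ because another choice $u'$ changes $\langle ut,t\rangle$ by $\langle(u'-u)t,ut\rangle$, which is integral.

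By (W1), for $g\in\widetilde G(\bA)$ we can write $\omega(g)(\phi\otimes\phi_{L_0})=\phi_g\otimes\phi_{gL_0}$ for a unique $\phi_g\in\cS_\Sigma$, which is again invariant.

\begin{defn}
The \emph{higher theta series} is $\Theta(g,\phi):=\theta_{gL_0}(\phi_g)$.
\end{defn}

The value of $\phi_L$ at $x\in\widehat\cF^\Sigma\otimes L^-$ is $\psi(\frac12\langle ux,x\rangle)$, and $\phi_L$ vanishes at the other points of $(\bV^\Sigma)^m$. So $\Theta$ is the usual theta series, with the sum over rational vectors replaced by the virtual class of horizontal sections.

\subsection{Modularity}

\begin{thm}\label{thm:main}
In each of the cases \textup{(O)}, \textup{(Sp)} and \textup{(U)}, let $\phi\in\cS_\Sigma$ be invariant under $\pi_1(S,\bar\eta)$. Then
\[
\Theta(\gamma g,\phi)=\Theta(g,\phi)\quad\text{in }\CH^d(S)
\]
for all $\gamma\in G(F)$ and $g\in\widetilde G(\bA)$.
\end{thm}

See Subsect.~\ref{ss:end}. Since $\omega$ is smooth, $\Theta(-,\phi)$ is also right invariant under an open subgroup. By Example~\ref{ex:moduli} we obtain:

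\begin{cor}
For all $m,n,r$, every level $K_\Sigma$ and every $K_\Sigma$-invariant $\phi$, the generating series of special cycles is a smooth function
\[
\mathrm{Sp}_{2m}(F)\backslash\mathrm{Mp}_{2m}(\bA)\to\CH^{mr}(\Sht^r_{\mathrm O(n),K_\Sigma}).
\]
\end{cor}

\begin{exam}\label{ex:level1}
Take $\Sigma=\varnothing$ and $\mathfrak d=\Omega$. Assume that we are in case (U) with $\chi$ unramified, or in case (O) with $n$ even and $\chi$ the discriminant character of $\bV$. For $g\in P(\bA)$ and $L=gL_0$, the standard formulas for $\omega$ give
\[
\Theta(g,1)=\chi(\det g|_{U^+})\,q^{n\deg\cE/2}\sum_a\psi_L(a)\,\pi_*[Z_\cE(a)].
\]
In case (O), invariance under the Weyl element exchanging $U^+$ and $U^-$ is a Riemann--Roch formula for special cycles:
\[
\pi_*[Z_{\cE^*}]=q^{\,n\deg\cE}\,\pi_*[Z_\cE].
\]
\end{exam}

\begin{rem}
The class $[Z(\cM)]$ is the fundamental class of the derived self-intersection of the zero section of $E(\cM)$. By the presentation \eqref{eq:delta} below, this self-intersection is the derived stack of horizontal sections. In case (U) it is the derived special cycle of \cite[\S\S5--6]{FYZ2}. So the series in Example~\ref{ex:level1} is that of \cite{FYZ2}, up to a constant factor and the choice of $\psi$. We do not use this comparison.
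\end{rem}

\subsection{Jacobi cycles}\label{ss:jac}

In this subsection the base is $S$ or the spectrum of an algebraically closed field. A \emph{pair} is an exact sequence of shtukas
\[
0\to\cW^+\to\cW\to\cW^-\to0,\qquad d(\cW^\pm)=d,
\]
with compatible $\Omega$-valued alternating forms on the terms of $\cW$, for which $\cW^+$ is isotropic. It is \emph{polarized} if $\cW^-$ is tight and the forms give isomorphisms $\cW_i^-\simeq\cHom(\cW_i^+,\Omega)$ for $0\le i\le r$.

The law \eqref{eq:law} makes $\cH=\cW\times\Omega$ a diagram of group schemes. It has the normal abelian subgroup $\cB=\cW^+\times\Omega$, with quotient $\cW^-$. The stack $E(\cH)$ of right $\cH$-torsors is defined as before.

\begin{prop}\label{prop:H}
The stack $E(\cH)$ is Deligne--Mumford, separated, of finite type, and smooth of relative dimension $2d$ over the base. The square
\[
\begin{tikzcd}
E(\cB)\ar{r}{\iota}\ar{d}&E(\cH)\ar{d}\\
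S\ar{r}{0}&E(\cW^-)
\end{tikzcd}
\]
is cartesian, $\iota$ is finite, and $[E(\cB)]=0^![E(\cH)]$.
\end{prop}

See Subsect.~\ref{ss:H}. By Lang's theorem, $E(\Omega)$ is the constant groupoid of $\Omega$-torsors on $X$. Let $\cl:E(\Omega)\to\Fq$ be the class map, and denote by $\cl$ also its composite with $E(\cB)\to E(\Omega)$.

As $\Omega$ is central in $\cH$, each $z\in E(\Omega)$ acts on $E(\cH)$ and $E(\cB)$ by a translation $R_z$. We write $\CH_*(-)^\psi$ for the direct summand on which $R_z^*$ acts by $\psi(\cl z)$ for all $z$. The \emph{Jacobi cycle} of the pair is
\[
J:=\iota_*\big(\psi(\cl)\cdot[E(\cB)]\big)\in\CH^d(E(\cH))^\psi .
\]

Every integral lattice $\Lambda\subset\bW$ defines a pair over $\bar\eta$, as follows. Choose a bundle $\cU$ on $X'$ with generic fibre $U$, and a divisor $D$ on $X$, such that $\Lambda$ lies between the Tate modules of $\cF\otimes\cU(-D)$ and $\cF\otimes\cU$. Let $\cW_\Lambda\subset\cF\otimes\cU$ be the preimage of the subsheaf of $(\cF\otimes\cU)|_D$ spanned by $\Lambda$. The lattices $\Lambda^+=\Lambda\cap\bW^+$ and $\Lambda^-=\Lambda/\Lambda^+\subset\bW^-$ give $\cW_\Lambda^\pm$ in the same way. This pair is polarized when $\Lambda$ is self-dual. We write $\cH_\Lambda$, $\cB_\Lambda$ and $J_\Lambda$ for the associated objects.

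For $h\in\bH$, let $h\cH_\Lambda$ be the sheaf of sections of $\cH_\Lambda$, with poles allowed over closed points $v$ of $X$, whose expansion at each $v$ is $h_v$ times a regular section. It is a right $\cH_\Lambda$-torsor over $\bar\eta$, and depends only on $hK_\Lambda$.

Call $\Lambda$ \emph{global} if $\Lambda=\Lambda_\Sigma\times(\widehat\cF^\Sigma\otimes L)$, with $L=gL_0$ as above and $\Lambda_\Sigma$ self-dual and stable under $\pi_1(S,\bar\eta)$. Then $D$ can be supported on $\Sigma$, and the construction gives a polarized pair over all of $S$. If moreover $h\in\bH_\Sigma$ and the coset $hK_{\Lambda_\Sigma}$ is fixed by $\pi_1(S,\bar\eta)$, then $h\cH_\Lambda$ is also defined over $S$. It gives a section $s_h:S\to E(\cH_\Lambda)$.

\begin{prop}\label{prop:pull}
For such $\Lambda$ and $h$, we have $s_h^!J_\Lambda=\theta_L(\rho(h)\phi_{\Lambda_\Sigma})$.
\end{prop}

See Subsect.~\ref{ss:pull}.

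\subsection{Outline of proof: cosupport and rigidity}

\begin{prop}[Cosupport]\label{prop:cosupp}
For a polarized pair over an algebraically closed field, the map
\[
\iota_*:\CH_j(E(\cB))^\psi\to\CH_j(E(\cH))^\psi
\]
is surjective for all $j$. In particular:
\begin{enumerate}
\item[(i)] $\CH_j(E(\cH))^\psi=0$ for $j>d$;
\item[(ii)] if $H^0(\cW_0^-)=0$, then $J$ spans $\CH_d(E(\cH))^\psi$.
\end{enumerate}
\end{prop}

See Sect.~\ref{sec:cosupp}. Parts (i) and (ii) yield the next two statements, in that order.

\begin{prop}[Rigidity]\label{prop:rigid}
For a polarized pair over $S$, the restriction map $\CH^d(E(\cH))^\psi\to\CH^d(E(\cH)_{\bar\eta})^\psi$ is injective.
\end{prop}

See Subsect.~\ref{ss:rigid}.

An element $\gamma\in G(F)$ induces isomorphisms $\cW_\Lambda\simeq\cW_{\gamma\Lambda}$ and $\gamma:E(\cH_\Lambda)\simeq E(\cH_{\gamma\Lambda})$. They are defined over $S$ when $\Lambda$ is global. If $\Lambda$ is self-dual, (W1) shows that
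\[
\omega(\gamma)\phi_\Lambda=c(\gamma,\Lambda)\,\phi_{\gamma\Lambda}
\]
for a scalar $c(\gamma,\Lambda)$.

\begin{prop}\label{prop:scalar}
For $\Lambda$ self-dual, $\gamma_*J_\Lambda=c(\gamma,\Lambda)\,J_{\gamma\Lambda}$ over $\bar\eta$.
\end{prop}

See Subsect.~\ref{ss:scalar}. Rigidity extends this identity over $S$ for global $\Lambda$, and Proposition~\ref{prop:pull} turns it into Theorem~\ref{thm:main}.

\section{First proofs}\label{sec:first}

\subsection{Proof of Proposition~\ref{prop:E}}\label{ss:E}

Let $p:X_S\to S$ be the projection. The stack $\Bun(\cM_i)$ of $\cM_i$-torsors is the vector bundle stack attached to $Rp_*\cM_i[1]$. It is smooth and of finite type over $S$, and so is $\Bun(\cM_i^\flat)$. By definition, $E(\cM)$ is the fibre over zero of
\begin{equation}\label{eq:delta}
\begin{gathered}
\delta:\prod_{i=1}^r\Bun(\cM_i^\flat)\to\prod_{i=1}^r\Bun(\cM_i),\\
\delta(x)_i=\alpha_ix_i-\beta_{i+1}x_{i+1}\quad(i<r),\qquad
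\delta(x)_r=\alpha_rx_r-\ft(\beta_1x_1).
\end{gathered}
\end{equation}
The Frobenius term has zero differential relative to $S$. The other terms form a triangular matrix with diagonal entries $\alpha_i$. Hence the relative tangent complex of $\delta$ is an iterated extension of the vector bundles $p_*\coker\alpha_i$, placed in degree zero. So $\delta$ is smooth and Deligne--Mumford of relative dimension $d(\cM)$. This proves (i), except for separatedness, which follows from (ii) because $E(\cM)$ is a group stack.

For (ii) we use the standard argument for special cycles (cf.\ \cite[\S7]{FYZ1}). A torsor $T$ defines an extension of shtukas $0\to\cM\to\cM_T\to\cO\to0$, and $Z(T)$ is the fibre over $1$ of $Z(\cM_T)\to Z(\cO)=\Fq$. So it is enough to treat $Z(\cM)$, over an affine base.

Sections of $\cM_0$ are represented by $\Spec\Sym Q_0$, for a finitely generated module $Q_0$ whose formation commutes with base change. Compatible chains of sections of $\cM_0,\cM_1^\flat,\dots,\cM_r$ are likewise represented by some $\Spec\Sym Q$. On each fibre a chain is determined by either of its ends. By Nakayama's lemma, the corresponding maps $b:Q_0\to Q$ and $a:\ft Q_0\to Q$ are surjective. Now $Z(\cM)$ is cut out by the equations
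\[
b(x)^q=a(\ft x),\qquad x\in Q_0 .
\]
Surjectivity of $b$ shows that $Z(\cM)$ is finite, and surjectivity of $a$ shows that it has no relative differentials.

For (iii), a lift of $T'\in E(\cM')(Y)$ to $E(\cM)$ is a horizontal section of $T'/\cM$. This is a torsor under the torsion sheaf $\cM'/\cM$, on which all the $\alpha_i$ and $\beta_i$ are isomorphisms. Its sections form an affine bundle over $Y$ with a Frobenius structure, and Lang's theorem applies. \qed

\subsection{Proof of Proposition~\ref{prop:H}}\label{ss:H}

Since $\Omega$ is central, the lifts of a $\cW$-torsor to an $\cH$-torsor form a pseudo-torsor under $E(\Omega)$. Lifts exist \'etale locally. Indeed, over an affine base each term $T_i^\flat$ lifts, because coherent $H^2$ vanishes. The failure of these lifts to be compatible is a point of the target of the map \eqref{eq:delta} for the shtuka $\Omega$, and that map is \'etale and surjective.

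Thus $E(\cH)\to E(\cW)$ is a torsor under the finite constant groupoid $E(\Omega)$. The first assertion now follows from Proposition~\ref{prop:E}(i).

A reduction of an $\cH$-torsor $T$ to $\cB$ is a horizontal section of $T/\cB$. So the square is cartesian, and $\iota$ is finite and unramified. Finally, $E(\cB)$ is smooth over the base of relative dimension $d$. Thus $\iota$ has the same codimension as the zero section of $E(\cW^-)$, and there is no excess intersection. \qed

\subsection{Proof of Proposition~\ref{prop:pull}}\label{ss:pull}

We drop $\Lambda$ from the notation for sheaves. Let $\bar h\in\bW^-_\Sigma$ be the image of $h$, and put $\phi=\rho(h)\phi_{\Lambda_\Sigma}$. The support of $\phi$ in $\bW_\Sigma^-$ is $-\bar h+\Lambda_\Sigma^-$. Choose $\cE$ as in \eqref{eq:theta}.

The pullback of $\iota$ along $s_h$ is $Z(T)$, where $T=h\cH/\cB$ is the $\cW^-$-torsor $\bar h+\cW^-\subset\cHom(\cE,\cF)$. Commutativity of Gysin maps gives
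\[
s_h^![E(\cB)]=s_h^!0^![E(\cH)]=0^![S]=[Z(T)].
\]
Write the points of $Z(T)$ as $-t$. By \eqref{eq:clopen}, $t$ ranges over the open and closed locus in $Z_\cE$ where $\phi(t_\Sigma)\ne0$, and the virtual classes agree. Since $s_h^!$ commutes with $\iota_*$, it remains to show that $\psi(\cl)=\phi(t_\Sigma)\psi_L(a)$ at each geometric point $-t$.

Regard $t$ as a rational section of $\cF_0\otimes U^-\subset\cF_0\otimes U$. The $\cB_0$-torsor attached to $-t$ consists of the sections of $h\cH_0$ lying over $-t$. Left multiplication by $(t,0)$ identifies it with the sheaf of rational sections of $\cB_0$ that lie in $(t,0)h\cH_0$. Therefore, if we factor
\[
(t,0)h=(w_x,z_x)\,k_x
\]
at each point $x$ of the curve, with $(w_x,z_x)$ in $\cB_0$ and $k_x$ regular, then $\cl=\sum_x\Res_xz_x$.

There are three kinds of points. At points not lying over a closed point of $X$, the section $(t,0)$ is regular. Over $\Sigma$, the factorization can be made in $\bH_\Sigma$, and it contributes
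\[
\psi(z_\Sigma)=\phi_{\Lambda_\Sigma}((t_\Sigma,0)h)=\phi(t_\Sigma).
\]
Over a place outside $\Sigma$, the section $ut$ is regular in $\cW_0$, and
\[
(t,0)=\big(t-ut,\tfrac12\langle ut,t\rangle\big)\,(ut,0).
\]
Together these places contribute $\psi_L(a)$. The last computation involves only $\cF_0$, so it holds wherever the legs are. \qed

\section{Proof of modularity assuming cosupport}\label{sec:mod}

\subsection{Proof of Proposition~\ref{prop:rigid}}\label{ss:rigid}

Let $\xi\in\CH_{\dim S+d}(E(\cH))^\psi$ vanish over $\bar\eta$. By Lemma~\ref{lem:spread}(i), it comes from a closed substack $S'\subsetneq S$. For each point $b$ of $S'$ we have $\dim S+d-\dim b>d$. So Proposition~\ref{prop:cosupp}(i) gives
\[
\CH_{\dim S+d-\dim b}(E(\cH)_{\bar b})^\psi=0 .
\]
Lemma~\ref{lem:spread}(ii), applied to $S'$ and its empty substack, shows that $\xi=0$. \qed

\subsection{The Heisenberg action}

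In this subsection and the next we work over $\bar\eta$. For an integral lattice $\Lambda$, put
\[
C_\Lambda=\CH_d(E(\cH_\Lambda))^\psi,\qquad N_\Lambda=\Lambda^\perp\times\Omega_\bA\subset\bH .
\]
Conjugation in the Heisenberg group is given by
\begin{equation}\label{eq:conj}
(w,z)(w',z')(w,z)^{-1}=(w',\,z'+\langle w,w'\rangle).
\end{equation}
So each $h\in N_\Lambda$ normalizes $K_\Lambda$ and the regular sections of $\cH_\Lambda$, and $h\cH_\Lambda$ is a bitorsor. Define an automorphism of $E(\cH_\Lambda)$ by
\[
R_h(T)=T\times^{\cH_\Lambda}h\cH_\Lambda .
\]
We have $R_{hh'}\simeq R_{h'}R_h$. Thus $h\mapsto R_h^*$ is a representation of $N_\Lambda/K_\Lambda$ on $C_\Lambda$, in which $\Omega_\bA$ acts by $\psi$.

For $\Lambda'\subset\Lambda$, the projection $p:E(\cH_{\Lambda'})\to E(\cH_\Lambda)$ is $N_\Lambda$-equivariant. Its fibre over $T$ consists of the horizontal sections of $T/\cH_{\Lambda'}$. As in Proposition~\ref{prop:E}(iii), it is therefore a Galois cover with group $K_\Lambda/K_{\Lambda'}=\Lambda/\Lambda'$, acting through the $R_h$. Hence $p^*$ identifies $C_\Lambda$ with the $K_\Lambda$-invariants of $C_{\Lambda'}$. It follows that
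\[
C:=\varinjlim_\Lambda C_\Lambda
\]
is a smooth representation of $\bH=\bigcup_\Lambda N_\Lambda$ with central character $\psi$, and that $C^{K_\Lambda}=C_\Lambda$.

\begin{lem}\label{lem:j}
There is a surjective $\bH$-equivariant map $j:\cS\to C$ such that $j(\phi_\Lambda)=J_\Lambda$ for every integral lattice $\Lambda$.
\end{lem}

\begin{proof}
Let $\phi\in\cS^{K_\Lambda}$, $h=(w,z)\in\bH$ and $l\in\Lambda^+$. By \eqref{eq:conj},
\[
\phi(h)=\phi(h\,(l,0))=\psi(\langle w,l\rangle)\,\phi(h).
\]
So $\phi(h)=0$ unless $w$ lies in the annihilator $\bW^++\Lambda^\perp$ of $\Lambda^+$. Thus $\phi$ is supported on $\bB N_\Lambda$. Consequently $\cS^{K_\Lambda}$ is the representation of $N_\Lambda$ induced from the line $\C\phi_\Lambda$. The inducing subgroup $(\bB\cap N_\Lambda)K_\Lambda$ has finite index, and acts on this line by $bk\mapsto\psi(b)$.

For $b=(w,z)\in\bB\cap N_\Lambda$, the automorphism $R_b$ lifts to the translation of $E(\cB_\Lambda)$ by the torsor $b\cB_\Lambda$. This translation adds $\Res z$ to $\cl$. Hence $R_b^*J_\Lambda=\psi(b)J_\Lambda$. By Frobenius reciprocity there is a unique $N_\Lambda$-map $j_\Lambda:\cS^{K_\Lambda}\to C_\Lambda$ taking $\phi_\Lambda$ to $J_\Lambda$.

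Let $\Lambda'\subset\Lambda$ and $e=[\Lambda^+:\Lambda'^+]$. The map $E(\cB_{\Lambda'})\to E(\cB_\Lambda)$ is finite \'etale of degree $e$ and preserves $\cl$. So $p_*J_{\Lambda'}=eJ_\Lambda$, and
\[
e\,p^*J_\Lambda=\sum_{k\in K_\Lambda/K_{\Lambda'}}R_k^*J_{\Lambda'}.
\]
We also have
\[
e\,\phi_\Lambda=\sum_{k\in K_\Lambda/K_{\Lambda'}}\rho(k)\phi_{\Lambda'},
\]
since both sides are $K_\Lambda$-invariant, are supported on $\bB K_\Lambda$, and take the value $e$ at the identity. Thus $j_{\Lambda'}(\phi_\Lambda)=p^*J_\Lambda$. As $\phi_\Lambda$ generates $\cS^{K_\Lambda}$, the maps $j_\Lambda$ are compatible and define $j$.

For surjectivity, choose a lattice $\Lambda^-\subset\bW^-$ so small that the associated bundle has no global sections. Let $\Lambda^+\subset\bW^+$ be its annihilator, and put $\Lambda=\Lambda^+\oplus\Lambda^-$. This lattice is self-dual, and $C_\Lambda=\C J_\Lambda$ by Proposition~\ref{prop:cosupp}(ii).

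For $\Lambda'\subset\Lambda$, the space $C_{\Lambda'}$ is a representation of the finite Heisenberg group of $\Lambda'^\perp/\Lambda'$ with central character $\psi$. By the Stone--von Neumann theorem, it is generated by its vectors fixed under the Lagrangian subgroup $\Lambda/\Lambda'$. So $J_\Lambda$ generates $C$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:scalar}}\label{ss:scalar}

If $j=0$, then all the $J_\Lambda$ vanish and there is nothing to prove. Otherwise $j$ is an isomorphism, because $\cS$ is irreducible.

The isomorphisms $\gamma:E(\cH_\Lambda)\simeq E(\cH_{\gamma\Lambda})$ define an action of $G(F)$ on $C$, which satisfies $\gamma_*R_h^*=R_{\gamma h}^*\gamma_*$. By (W1) and Schur's lemma,
\[
j^{-1}\gamma_*j=\kappa(\gamma)\,\omega(\gamma)
\]
for a character $\kappa$ of $G(F)$. We claim that $\kappa=1$. In case (O) this holds because $\mathrm{Sp}_{2m}(F)$ is perfect.

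In the other cases, let $p\in P(F)$. Then $p$ carries $\cB_\Lambda$ onto $\cB_{p\Lambda}$, compatibly with the projections to $\Omega$. So $p_*J_\Lambda=J_{p\Lambda}$. By (W2) we also have $\omega(p)\phi_\Lambda=\phi_{p\Lambda}$, and hence $\kappa(p)=1$. The kernel of $\kappa$ is thus a normal subgroup of $G(F)$ containing the rational points of a Borel subgroup. By the Bruhat decomposition it is all of $G(F)$.

We conclude that
\[
\gamma_*J_\Lambda=j(\omega(\gamma)\phi_\Lambda)=c(\gamma,\Lambda)\,J_{\gamma\Lambda}
\]
in $C$, and therefore in its subspace $C_{\gamma\Lambda}$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:end}

Fix $\gamma\in G(F)$, a lattice $L=gL_0$ and an invariant $\phi\in\cS_\Sigma$. Write $\omega(\gamma)(\phi\otimes\phi_L)=\phi'\otimes\phi_{\gamma L}$. By the definition of $\Theta$, it is enough to show that
\begin{equation}\label{eq:goal}
\theta_L(\phi)=\theta_{\gamma L}(\phi').
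\end{equation}

Choose a self-dual lattice $\Lambda_\Sigma$ in the symplectic space $\bW_\Sigma$. Since $\cS_\Sigma$ is irreducible, $\phi$ is a finite linear combination of functions $\rho(h)\phi_{\Lambda_\Sigma}$ with $h\in\bH_\Sigma$.

Pullback along a connected finite \'etale cover of $S$ is injective on Chow groups and commutes with \eqref{eq:theta}. We may therefore assume that $\pi_1(S,\bar\eta)$ stabilizes $\Lambda_\Sigma$ and the finitely many cosets $hK_{\Lambda_\Sigma}$. It then also stabilizes their images under $\gamma$. By linearity we may assume that $\phi=\rho(h)\phi_{\Lambda_\Sigma}$.

Put $\Lambda=\Lambda_\Sigma\times(\widehat\cF^\Sigma\otimes L)$ and $c=c(\gamma,\Lambda)$. Then $\Lambda$ and $\gamma\Lambda$ are global, and (W1) gives $\phi'=c\,\rho(\gamma h)\phi_{\gamma\Lambda_\Sigma}$.

The classes $\gamma_*J_\Lambda$ and $cJ_{\gamma\Lambda}$ lie in $\CH^d(E(\cH_{\gamma\Lambda}))^\psi$. They agree over $\bar\eta$ by Proposition~\ref{prop:scalar}, and hence over $S$ by Proposition~\ref{prop:rigid}. Since $s_{\gamma h}=\gamma\circ s_h$, Proposition~\ref{prop:pull} gives
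\[
\theta_L(\phi)=s_h^!J_\Lambda=s_{\gamma h}^!\gamma_*J_\Lambda=c\,s_{\gamma h}^!J_{\gamma\Lambda}=\theta_{\gamma L}(\phi').
\]
This is \eqref{eq:goal}. \qed

\section{Proof of the cosupport property}\label{sec:cosupp}

In this section $k$ is an algebraically closed field containing $\Fq$.

\subsection{Duality}

The following lemma is a case of the duality between connected components and homomorphisms that underlies flat duality for curves \cite{AM}. We prove it directly.

\begin{lem}\label{lem:dual}
Let $\cM$ be a shtuka over $k$ and let $x\in E(\cM)(k)$. Suppose that $\cl(\lambda_*x)=0$ for every morphism of shtukas $\lambda:\cM\to\Omega$. Then there is a morphism $\mathbf A^1\to E(\cM)$ taking $0$ to the origin and $1$ to $x$.
\end{lem}

\begin{proof}
Regard $A=\bigoplus_{i=1}^rH^1(\cM_i^\flat)$ and $B=\bigoplus_{i=1}^rH^1(\cM_i)$ as vector groups. The map \eqref{eq:delta} induces a homomorphism
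\[
\delta=\alpha-\varphi:A\to B,
\]
where $\varphi$ is the Frobenius term and $\alpha$ is linear. The map $\alpha$ is surjective, being triangular with surjective diagonal entries. So $\delta$ is smooth and surjective, and its kernel $\Gamma$ is a smooth unipotent group with an action of $\Fq$. Let $\bar x\in\Gamma$ be the class of $x$.

\emph{Step 1: every $\Fq$-linear homomorphism $\mu_0:\Gamma\to\Fq$ kills $\bar x$.}
A homomorphism from a closed subgroup of a vector group to $\mathbf G_a$ extends to the whole vector group \cite[IV, \S3, no.~6]{DG}. After averaging over $\Fq^\times$, we obtain an $\Fq$-linear extension $\mu:A\to\mathbf G_a$ of $\mu_0$. Then $\mu-\mu^q$ vanishes on $\Gamma$, so
\[
\mu-\mu^q=\lambda\circ\delta
\]
for an $\Fq$-linear homomorphism $\lambda:B\to\mathbf G_a$.

Since $k$ is perfect, $\lambda$ is a sum of $q^i$th powers of linear forms. It can therefore be written as a linear form plus $\lambda'-\lambda'^q$, with $\lambda'$ an $\Fq$-linear homomorphism. Replace $\mu$ by $\mu-\lambda'\circ\delta$, which does not change it on $\Gamma$. We may then assume that $\lambda$ is linear. Now $\mu-\mu^q$ has degree at most $q$, so $\mu$ is linear too. Comparing homogeneous parts gives
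\[
\mu=\lambda\circ\alpha,\qquad\mu^q=\lambda\circ\varphi .
\]

By Serre duality, $\lambda$ is a tuple of maps $\lambda_i:\cM_i\to\Omega$ for $1\le i\le r$. Define $\lambda_0:\cM_0\to\Omega$ by $\ft\lambda_0=\lambda_r$. For $y=(y_i)\in A$, the second equation says that $\mu(y)=\lambda_0\beta_1y_1$. The first then reads
\[
\lambda_0\beta_1y_1=\sum_{i=1}^r\lambda_i\alpha_iy_i-\sum_{i=2}^r\lambda_{i-1}\beta_iy_i .
\]
By Serre duality again, $\lambda_{i-1}\beta_i=\lambda_i\alpha_i$ as maps $\cM_i^\flat\to\Omega$, for $1\le i\le r$. So the $\lambda_i$ form a morphism of shtukas $\lambda:\cM\to\Omega$, and $\mu_0(\bar x)=\cl(\lambda_*x)=0$.

\emph{Step 2: construction of the line.}
The group $\pi_0(\Gamma)$ is a finite $\Fq$-vector space. By Step 1, $\bar x$ lies in the identity component of $\Gamma$. That component is an affine space, so we can join $0$ to $\bar x$ by a morphism $\mathbf A^1\to\Gamma$.

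Torsors under a vector bundle of $X_k$, pulled back to $X\times\mathbf A^1_k$, are classified by maps from $\mathbf A^1$ to its $H^1$. So our morphism lifts to $E(\cM)$. Two points of $E(\cM)(k)$ with the same class in $\Gamma$ differ by a point in the image of
\[
\bigoplus_{i=1}^rH^0(\cM_i)\to E(\cM),
\]
the homomorphism that changes the gluing isomorphisms. Adding a suitable affine map from $\mathbf A^1$ to this vector space corrects the two endpoints.
\end{proof}

\subsection{Fibres away from the zero section}

\begin{lem}\label{lem:fibre}
Consider a polarized pair over $k$, and let $y\in E(\cW^-)(k)$ be a torsor with no horizontal section. Then the fibre $E(\cH)_y$ satisfies $\CH_*(E(\cH)_y)^\psi=0$.
\end{lem}

\begin{proof}
We may assume that the fibre has a point $T$. Let $\cM=T\times^{\cH}\cB$ be the twist of $\cB$ by $T$ under conjugation. It is the sheaf of automorphisms of $T$ that induce the identity of $T/\cB=y$. By \eqref{eq:conj} the conjugation action is linear, so $\cM$ is a shtuka. It sits in an extension
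\[
0\to\Omega\to\cM\to\cW^+\to0 .
\]
Send a point $T'$ of the fibre to the torsor of isomorphisms $T\to T'$ over $y$. This identifies $E(\cH)_y$ with $E(\cM)$. Under this identification, $R_z$ is translation by the image of $z$ under $E(\Omega)\to E(\cM)$.

We claim that there is no retraction of shtukas $\cM\to\Omega$. A local section of $T_i$ identifies $\cM_i$ with $\cW_i^+\times\Omega$, and so gives a local retraction $\cM_i\to\Omega$. By \eqref{eq:conj}, multiplying the section by $(w,z)$ changes this retraction by the functional $-\langle w,-\rangle$ on $\cW_i^+$. Since $\cW_i^-\simeq\cHom(\cW_i^+,\Omega)$, we obtain an isomorphism from $y_i$ to the sheaf of retractions of $\cM_i$.

A retraction of shtukas would thus give sections of $y_0,\dots,y_r$ which agree generically and are compatible with Frobenius. As $\cW^-$ is tight, we have $y_i^\flat=y_{i-1}\cap y_i$. So these sections would form a horizontal section of $y$. This proves the claim.

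Every morphism of shtukas $\lambda:\cM\to\Omega$ restricts to a scalar in $\Fq$ on $\Omega$. By the claim, this scalar is zero. Lemma~\ref{lem:dual} now shows that the image in $E(\cM)$ of any $z\in E(\Omega)$ is joined to the origin by an affine line. By homotopy invariance, $R_z^*$ is the identity on $\CH_*(E(\cM))$. Since $\psi$ is nontrivial, the $\psi$-part vanishes.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cosupp}}

Let $B_0\subset E(\cW^-)$ be the image of the zero section, which is closed by Proposition~\ref{prop:E}(ii). A geometric point outside $B_0$ is a torsor with no horizontal section. Apply Lemma~\ref{lem:fibre} over the field of definition of each such point. By Lemma~\ref{lem:spread}(ii), every class in $\CH_j(E(\cH))^\psi$ comes from the preimage of $B_0$.

The stack $E(\cB)$ is finite and surjective over that preimage. So pushforward from $E(\cB)$ is surjective on Chow groups, and hence on their $\psi$-parts. This proves the first assertion.

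Part (i) follows because $E(\cB)=E(\cW^+)\times E(\Omega)$ has dimension $d$. In case (ii), there is no nonzero map $\cW_0^+\to\Omega$, and so no nonzero morphism of shtukas $\cW^+\to\Omega$. By Lemma~\ref{lem:dual}, the smooth stack $E(\cW^+)$ is connected. Thus $\CH_d(E(\cB))^\psi$ is spanned by $\psi(\cl)\cdot[E(\cB)]$. \qed

\appendix

\section{Chow groups in families}\label{sec:spread}

For a point $b$ of a Deligne--Mumford stack, we write $\dim b$ for the dimension of its closure, and $\bar b$ for a geometric point algebraic over it.

\begin{lem}\label{lem:spread}
Let $Y\to B$ be a morphism of Deligne--Mumford stacks of finite type over a field. Let $E(\Omega)$ act on $Y$ over $B$, and let $\xi\in\CH_j(Y)^\psi$.
\begin{enumerate}
\item[(i)] Suppose that $B$ is reduced and that $\xi$ vanishes on $Y_{\bar b}$, where $b$ is the generic point of an irreducible component of $B$. Then $\xi$ comes from $\CH_j(Y_{B'})^\psi$ for a closed substack $B'$ not containing $b$.
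\item[(ii)] Let $B_0\subset B$ be closed. Suppose that $\CH_{j-\dim b}(Y_{\bar b})^\psi=0$ for all $b\notin B_0$. Then $\xi$ comes from $\CH_j(Y_{B_0})^\psi$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Some integral open neighbourhood $B^\circ$ of $b$ has a finite \'etale cover by an integral scheme \cite[\S6]{LMB}. A rational equivalence over $\bar b$ is defined over a finite extension of the function field of this scheme, and it spreads out. So, after shrinking $B^\circ$, the class $\xi$ vanishes on pullback along a finite flat cover of $B^\circ$. Pushing forward and dividing by the degree shows that $\xi$ vanishes over $B^\circ$. Now use the localization sequence, which remains exact on $\psi$-parts.

(ii) Choose a minimal reduced closed substack $B'\supset B_0$ from which $\xi$ comes. If $B'$ had a generic point outside $B_0$, then (i) would let us remove a neighbourhood of that point disjoint from $B_0$. This contradicts minimality.
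\end{proof}

\end{document}
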